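# Infrared freedom of the hyperbolic sigma model in two dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Perturbation theory predicts that two-dimensional sigma models with negatively curved target become free at long distances. We prove this for the lattice model with target $\mathrm H^n$, $n\ge2$, at fixed, sufficiently weak coupling and uniformly in the volume. The invariant two-point function grows like $(\log|x|)^{n/(n-1)+o(1)}$, and the distance between two spins like $\log\log|x|$. The horospherical field, normalized by the one-loop running coupling, converges to the Gaussian free field.

## 1. Introduction

Since the work of Polyakov [P] and Friedan [F], the long-distance behavior of a two-dimensional sigma model has been expected to depend on the curvature of its target. For spheres the coupling grows and a mass is generated; see [O, DHY] for recent proofs of mass generation. Negatively curved targets arise in the theory of disordered electrons [W], and for them the prediction is the opposite. The coupling should vanish logarithmically, the continuum limit should be free, and correlations should be universal powers of $\log|x|$. The purpose of this article is to prove this prediction for real hyperbolic space.

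Let $\Lambda=(\mathbb Z/N\mathbb Z)^2$ and attach to each site a spin $u_x\in\mathrm H^n$. The Gibbs measure is
$$\exp\Big(-\beta\sum_{x\sim y}\cosh d(u_x,u_y)\Big)\prod_{x\ne0}du_x ,\tag{1.1}$$
where $d$ is the hyperbolic distance and the sum is over edges. The spin $u_0$ is pinned, which makes the measure finite. We write $\langle\cdot\rangle_0$ for the normalized expectation, $|x|$ for the Euclidean distance from $0$ on the torus, and
$$k=n-1,\qquad \beta(r)=\beta+\frac{k}{2\pi}\log r .$$

**Theorem 1.1.** *Given $n\ge2$ and $\lambda_0\ge1$ there is $\beta_0$ such that, for every $\beta\ge\beta_0$ and $0\le\lambda\le\lambda_0$,*
$$\big\langle\cosh^\lambda d(u_0,u_x)\big\rangle_0=(\log|x|)^{\lambda(\lambda+k)/k+o(1)}$$
*as $|x|\to\infty$, uniformly in $N$. In the same limit $d(u_0,u_x)$ has mean $(1+o(1))\log\log|x|$. After centering and division by $\sqrt{\log\log|x|}$ it converges in law to a Gaussian of variance $2/k$.*

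For the second result let $(t_x,s_x)\in\mathbb R\times\mathbb R^k$ be the horospherical coordinates of $u_x$, recalled in Sect. 3.

**Theorem 1.2.** *Let $N\to\infty$, and let $\beta\ge\beta_0$ depend on $N$ in any way. For every smooth $f$ of mean zero on $(\mathbb R/\mathbb Z)^2$,*
$$\sqrt{\beta(N)}\;N^{-2}\sum_xf(x/N)\,\big(t_x-\langle t_x\rangle_0\big)$$
*converges in law to a centered Gaussian of variance $(f,(-\Delta)^{-1}f)$.*

*Remark.* Thus no tuning of the coupling in the range $\beta\ge\beta_0$ gives an interacting limit for $t$. The exponents in Theorem 1.1 do not depend on $\beta$. We expect both theorems to hold for all $\beta>0$, but do not prove this.

Spencer and Zirnbauer [SZ] proved symmetry breaking for the $\mathrm H^2$ model in three or more dimensions. Their only remark on two dimensions concerns volumes at most exponential in $\beta$. Bauerschmidt, Helmuth and Swan [BHS] proved a Mermin–Wagner theorem for these models; see also the survey [BH]. To our knowledge the best upper bound on the two-point function was a power of $|x|$, which follows from the method of [SZ]. Duncan, Niedermaier and Weisz [DNW] examined the question of triviality by simulation and to subleading order in $1/n$. The double logarithm in their expansion is consistent with Theorem 1.1.

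Our starting point is the idea of [SZ]: integration over $s$ leaves a convex action for $t$, to which the Brascamp–Lieb inequality applies. In [SZ] the non-local part of the Hessian is shown to be non-negative and then dropped. We keep it and show that in two dimensions it produces the running coupling $\beta(r)$.

This requires control, on all scales, of the network with conductances $e^{t_x+t_y}$. When $t$ is a Gaussian free field, such networks were studied by Biskup, Ding and Goswami [BDG] and by Ding and Wang [DW]. Our field is not Gaussian, and we use only its convexity and lattice symmetries. Playing concentration against crossing estimates in an induction on scales goes back to Ding and Dunlap [DD]. We close the induction by compactness, in the spirit of [AL, DM]. Free field limits for local gradient actions, where the stiffness stays finite, are proved in [NS, BCS].

Sect. 2 recalls the prediction. The Hessian is computed in Sect. 3, and the inequalities we use are stated in Sect. 4. Sects. 5 and 6 treat a translation-invariant auxiliary measure. In Sect. 7 we return to the pinned measure and prove both theorems. The homogenization step is proved in the Appendix.

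Besides small $\beta$, several questions remain open. We do not treat the joint limit of $t$ and $s$, and we do not remove the $o(1)$ from the exponent in Theorem 1.1.

## 2. Origin of the prediction

This section is heuristic and is not used later.

At one loop the stiffness changes with $\log r$ at a rate proportional to minus the Ricci curvature of the target. For $\mathrm H^n$ this gives $\beta(r)$. As the scale decreases from $r$ to $1$, a block spin should perform a Brownian motion on $\mathrm H^n$ for a time
$$\sigma^2=\int_1^r\frac{dr'}{2\pi r'\beta(r')}=\frac1k\log\frac{\beta(r)}{\beta}.$$
Two spins at separation $r$ are then joined by a Brownian path of duration $2\sigma^2$. Hyperbolic Brownian motion has speed $k/2$ and Gaussian radial fluctuations. So the distance should have mean $k\sigma^2$ and variance $2\sigma^2$, as in Theorem 1.1.

## 3. The effective action and its Hessian

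We identify edges with their midpoints. For a function $g$ on sites, $\nabla_eg$ is its difference along $e$ and $g_e$ is its average over the ends of $e$. For an ordered pair of edges put $[g]=g_e-g_{e'}$. The closed sup-norm ball is $B(x,r)$. We assume $\beta\ge1$. Constants $c,C$ may depend on $n$ and $\lambda_0$, but never on $\beta$ or $N$.

In horospherical coordinates the volume element is $e^{kt}dt\,ds$, the pinned spin is $(0,0)$, and
$$\cosh d(u_x,u_y)=\cosh(t_x-t_y)+\tfrac12e^{t_x+t_y}|s_x-s_y|^2 .$$
Put $c_e=e^{2t_e}$ and $\mathcal E(u)=\sum_ec_e(\nabla_eu)^2$. Let $D(t)$ be the matrix of $\mathcal E$ on functions vanishing at $0$. For a real function $\nu$ with $\sum\nu_x=1$ define
$$A_\nu(t)=\beta\sum_e\cosh\nabla_et+\frac k2\log\operatorname{Det}D(t)-k\sum_xt_x+k(\nu,t).$$
This is a function of $t$ modulo constants. Let $P_\nu$ be the probability measure with density proportional to $e^{-A_\nu}$, and $\langle\cdot\rangle_\nu$ its expectation.

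Integrating over $s$ shows that $P_{\delta_0}$ is the law of $t$ under (1.1). For uniform $\nu$ we omit the subscript. By the matrix-tree theorem, $P$ is invariant under translations and quarter turns.

Let $Y=Y(t)$ be the orthogonal projection of $\ell^2(\text{edges})$ onto the vectors $\sqrt c\,\nabla u$. This is the transfer current matrix of [BP]. Set
$$T(g,\varphi)=\sum_{e,e'}Y(e,e')^2\,[g][\varphi].$$
We use the same letter for a bilinear form and its matrix.

**Lemma 3.1.** *The Hessian of $A_\nu$ is*
$$H(g,g)=\beta\sum_e\cosh(\nabla_et)(\nabla_eg)^2+k\,T(g,g),$$
*and $\|\partial_gY\|_{\rm HS}^2=T(g,g)$.*

*Proof.* Regard $g$ as a multiplication operator on edges. Differentiation gives $\partial_g\log\operatorname{Det}D=2\operatorname{Tr}gY$ and $\partial_gY=(1-Y)gY+Yg(1-Y)$. Hence
$$\operatorname{Tr}g\,\partial_gY=\|\partial_gY\|^2_{\rm HS}=2\|(1-Y)gY\|^2_{\rm HS}=\|gY-Yg\|_{\rm HS}^2=T(g,g).\qquad\square$$

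In particular $H\ge-\beta\Delta$. That the determinant is log-convex by itself is known; see [BS].

## 4. Consequences of convexity

**Theorem 4.1** ([BL, M]). *Let $e^{-A}$ be a smooth probability density on a Euclidean space, with $A''\ge Q>0$ for a constant matrix $Q$. Then for locally Lipschitz $\Phi\in L^2$, vectors $\sigma$ and Borel sets $\mathcal A,\mathcal B$,*
$$\operatorname{Var}\Phi\le\big\langle(\Phi',(A'')^{-1}\Phi')\big\rangle,\qquad \big\langle e^{(\sigma,t-\langle t\rangle)}\big\rangle\le e^{(\sigma,Q^{-1}\sigma)/2},\tag{4.1}$$
$$\operatorname{Prob}(\mathcal A)\operatorname{Prob}(\mathcal B)\le\exp\Big(-\tfrac14\inf_{t\in\mathcal A,\,t'\in\mathcal B}(t-t',Q(t-t'))\Big).\tag{4.2}$$

We take $Q=-\beta\Delta$. For $\sigma$ of total mass zero put
$$\|\sigma\|_{-1}=\sup_{\|\nabla\varphi\|\le1}(\sigma,\varphi),\qquad \|\sigma\|_*=\sup_{H(\varphi,\varphi)\le1}(\sigma,\varphi)\le\beta^{-1/2}\|\sigma\|_{-1}.$$
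Then (4.1) reads $\operatorname{Var}_\nu\Phi\le\langle\|\Phi'\|_*^2\rangle_\nu$.

The next lemma reduces both theorems to finding a deterministic approximate solution of $Hg=\rho$.

**Lemma 4.2.** *Let $\sum\rho_x=0$, $X=(\rho,t-\langle t\rangle_\nu)$ and $\varepsilon^2=\langle\|Hg-\rho\|_*^2\rangle_\nu$. Then*
$$\big|\langle X^2\rangle_\nu-(\rho,g)\big|\le\varepsilon\langle X^2\rangle_\nu^{1/2}.$$
*If $(\rho,g)\to\sigma^2$ and $\varepsilon\to0$, then $X$ converges in law to a centered Gaussian of variance $\sigma^2$.*

*Proof.* The variable $Z=\partial_gA_\nu$ satisfies the Ward identity $\langle Z\Phi\rangle_\nu=\langle\partial_g\Phi\rangle_\nu$. It has mean zero and gradient $Hg$, so $\langle(X-Z)^2\rangle_\nu\le\varepsilon^2$. Taking $\Phi=X$ gives the first claim. Taking $\Phi=e^{i\tau X}$ shows that the characteristic function $\psi$ of $X$ obeys $|\psi'+(\rho,g)\tau\psi|\le\varepsilon$. $\square$

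## 5. Bounds on the conductances

The numbers $r_j=16^j$ will be called *scales*. Let $\mathsf C(x,r)$ be the least energy of a function equal to $1$ on $B(x,r)$ and to $0$ at sup-distance at least $2r$ from $x$. The minimizer is called its *potential*. Let $\mathsf C^*(x,r)$ be the same quantity for the dual network, with conductances $1/c_e$ and center $x+(\frac12,\frac12)$. Set
$$\Theta(x,r)=\max\{\mathsf C(x,r)\,\mathsf C^*(x,4r),\ \mathsf C(x,4r)\,\mathsf C^*(x,r)\}.$$
This depends only on $\nabla t$ in the annulus $U(x,r)=\{r\le|z-x|_\infty\le8r\}$. For fixed $x$, the annuli of different scales are disjoint.

Fix $K$ so that $\Theta\le K/4$ both for $t\equiv0$, at all scales, and for the Dirichlet integral on $\mathbb R^2$. A scale $r$ is *good at $x$* if $\Theta(x,r)\le K$. The deterministic statements below hold equally for the dual network.

**Lemma 5.1.** *For every $u$ there is a circuit $\gamma$ around $x$ in $\{r\le|z-x|_\infty\le2r\}$ such that $(\sum_{e\in\gamma}|\nabla_eu|)^2$ is at most $\mathsf C^*(x,r)$ times the energy of $u$ in that annulus.*

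*Proof.* Let $\chi^*$ be the dual potential. For $0<\tau<1$, the edge boundary of $\{\chi^*>\tau\}$ contains the dual of such a circuit. Averaging over $\tau$ bounds the least variation by $\sum|\nabla\chi^*||\nabla u|$. Apply the Schwarz inequality. $\square$

A *constraint* consists of a grid of closed lattice squares $Q$ and closed intervals $I_Q$. It requires $u(Q)\subset I_Q$, and we take $I_Q=\{0\}$ outside a bounded region. Potentials are energy minimizers for constraints.

Call $u$ *minimal at $(x,r)$* in either of two cases:

- $u$ is harmonic in $B(x,9r)$;
- $u$ minimizes $\mathcal E$ under a constraint of mesh at least $20r$, and every grid line meeting $B(x,9r)$ meets $B(x,r)$.

For given $x$, the condition on grid lines excludes at most two scales among those allowed by the mesh.

**Lemma 5.2.** *There is $\theta=\theta(K)<1$ such that, if $r$ is good at $x$ and $u$ is minimal at $(x,r)$, then*
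$$\mathcal E(u;B(x,r))\le\theta\,\mathcal E(u;B(x,9r)),\qquad \operatorname{osc}_{B(x,r)}u\le\theta\operatorname{osc}_{B(x,9r)}u .$$
*If $q\ge1$ of the scales in $[r,r']$ are good at $x$, then*
$$\sum_{e\subset B(x,r)}\ \sum_{e'\cap B(x,9r')=\emptyset}Y(e,e')^2\le K\theta^{q-1}.\tag{5.1}$$

*Proof.* Write $B_r=B(x,r)$. The squares meeting $B_{9r}$ share a vertex $v\in B_r$, so $m=u(v)$ lies in all their intervals. (In the harmonic case take $v=x$.) Each of these squares meets every circuit around $B_r$ in $B_{8r}$. Truncating $u$ inside such a circuit to its range on the circuit is therefore admissible. Hence $u$ obeys the maximum principle inside the circuit.

For the energy we use Widman's hole-filling argument. Let $\mathcal E'=\mathcal E(u;B_{9r})-\mathcal E(u;B_r)$. By Lemma 5.1, $|u-m|^2\le\mathsf C^*(x,4r)\,\mathcal E'$ on $B_{4r}$. Compare $u$ with the admissible function $u-\chi(u-m)$, where $\chi$ is the potential of $\mathsf C(x,r)$. This gives $\mathcal E(u;B_r)\le(2K+1)\mathcal E'$, which is the first bound.

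For the oscillation we use Moser's logarithmic estimate. Normalize the range of $u$ on $B_{9r}$ to $[0,1]$, and assume by symmetry that $m\ge\frac12$. For $\epsilon>0$ the function $h=\min(u,m)+\epsilon$ is positive and superharmonic on $B_{8r}$. If $\tilde\chi$ is the potential of $\mathsf C(x,4r)$, then
$$0\le\mathcal E(h,\tilde\chi^2/h)=\mathcal E(\tilde\chi)-\sum_{e=yz}c_eh_yh_z\big(\nabla_e(\tilde\chi/h)\big)^2 .$$
Hence $\mathcal E(\log h;B_{4r})\le\mathsf C(x,4r)$. By Lemma 5.1, $\log h$ varies by at most $\sqrt K$ on some circuit around $B_r$. This circuit contains a point where $u\ge m$. Letting $\epsilon\to0$, we get $u\ge\frac12e^{-\sqrt K}$ on $B_r$.

For (5.1) write $Y(\cdot,e')=\sqrt c\,\nabla h_{e'}$ with $h_{e'}(x)=0$. Suppose first that $r'=r$ is good. A combination of the $h_{e'}$ whose coefficients have unit $\ell^2$ norm is harmonic in $B_{9r}$ and has energy at most $1$. Lemma 5.1 therefore gives $\sum_{e'}h_{e'}^2\le\mathsf C^*(x,4r)$ on $B_{4r}$. For harmonic $h$,
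$$\mathcal E(\chi h)=\sum_{e=yz}c_eh_yh_z(\nabla_e\chi)^2 .\tag{5.2}$$
Summing over $e'$ gives the bound $K$. In general, apply this at the largest good scale and use the decay of energy at the others. $\square$

For a scale $r$, let $J(x,r)\ge0$ be the least integer with the following property. Whenever $j>J$, $r_j\le r$ and $y\in B(x,16r)\cap(x+(r/r_j)\mathbb Z^2)$, at least half of the scales $r/r_1,\dots,r/r_j$ are good at $y$.

Fix $\alpha\in(0,1]$ with $16^{-\alpha}\ge\sqrt\theta$. Let $\mu$ be the normalized energy measure $c_e(\nabla_eu)^2/\mathcal E(u)$ of the minimizer for a constraint of mesh $r/r_i$. By Lemma 5.2,
$$\mu(B(y,b))\le C_i\,16^{\alpha J(x,r)}(b/r)^\alpha\qquad(y\in B(x,10r),\ 1\le b\le r).\tag{5.3}$$
In the same way, bounded minimizers and bounded harmonic functions are Hölder continuous on scale $r$, with constants controlled by $J$. Finally define
$$\Xi(x,r)=\max_{y\in B(x,r),\,1\le b\le r}(r/b)^\alpha\sum_{e\subset B(y,b)}\ \sum_{|e'-e|\ge r/2}Y(e,e')^2 .$$
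Using (5.1) for small balls, and covering larger balls by small ones, we get
$$\Xi(x,r)\le C\,16^{3J(x,r)}.\tag{5.4}$$

**Lemma 5.3.** *Let $U$ be a connected union of at most $M$ grid squares of side $r$. Let $\mu$ be a measure on its edges with $\mu(B(y,b))\le M(b/r)^\alpha$ for all $y$ and $1\le b\le r$. Suppose $\|\nabla g\|_U\le1$. Let $\bar g$ be the mean of $g$ on $U$, and let $g^j$ be its averages on the subsquares of side $r/r_j$. Then, with constants depending on $M$,*
$$\|g-g^j\|_{L^2(\mu)}\le Cr_j^{-\alpha/2},\qquad\mu(|g-\bar g|>\tau)\le Ce^{-c\tau^2}.$$

*Proof.* Assign each edge to a nested sequence of squares containing it, and put $g^j=g$ when $r_j>r$. On a square $Q$ of generation $j$, the Poincaré inequality gives $|g^{j+1}-g^j|\le C\|\nabla g\|_Q$. Thus $\|g^{j+1}-g^j\|^2_{L^2(\mu)}\le Cr_j^{-\alpha}$, and the first bound follows. The logarithmic bound on planar resistance gives $|g^j-\bar g|\le C\sqrt{j+1}$. Choose $j$ to be a small multiple of $\tau^2$ and apply Chebyshev's inequality. $\square$

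Call $r$ *$\delta$-good at $x$* if it is good for every field $t+g$ with $\|\nabla g\|_{U(x,r)}\le\delta$. Using the old minimizer as a trial function shows that replacing $t$ by $t+g$ multiplies a minimal energy by at most
$$\int e^{2g}d\mu ,\tag{5.5}$$
and a dual one by at most $\int e^{-2g}d\mu$. The factors $e^{\pm2\bar g}$ cancel in $\Theta$. By (5.3) and Lemma 5.3 we can therefore fix an absolute constant $\delta>0$ such that
$$\Theta(x,r)\le K/2\ \text{ and }\ J(x,r)=0\quad\Longrightarrow\quad r\text{ is $2\delta$-good at }x.\tag{5.6}$$

Call a scale *regular* if it is $2\delta$-good at $0$ with $P$-probability at least $9/10$.

**Lemma 5.4.** *Given $m$ regular scales, the probability that at least half of them fail to be $\delta$-good at $x$ is at most $2e^{-\beta\delta^2m/14}$.*

*Proof.* By Markov's inequality, with probability at least $1/2$ at least $4m/5$ of the scales are $2\delta$-good. Such a field differs from any field in the stated event by more than $\delta$, in gradient norm, on each of at least $3m/10$ disjoint annuli. Apply (4.2). $\square$

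From now on $\beta$ is large. If all scales below $r$ are regular, a union bound over grid points gives
$$P(J(x,r)\ge j)\le Ce^{-\beta\delta^2j/20}\qquad(j\ge1).\tag{5.7}$$

The following statement is proved in the Appendix.

**Proposition 5.5.** *Consider a sequence of triples $(\beta,N,r)$, with $r$ a scale, $r\to\infty$, $N/r\to\infty$, and all scales below $r$ regular. Assume:*

(S) *for any two fixed squares $Q,Q'\subset\mathbb R^2$, the averages of $t$ over $rQ$ and $rQ'$ differ by $o(1)$ in $P$-probability.*

*Then $P(\Theta(0,r)\le K/2)\to1$. Moreover, in probability and vaguely off the diagonal,*
$$\sum_{e,e'}Y(e,e')^2\,\delta_{(e/r,\,e'/r)}\longrightarrow\frac{dz\,dz'}{2\pi^2|z-z'|^4}.\tag{5.8}$$

By (4.1), condition (S) holds whenever $\beta\to\infty$.

**Theorem 5.6.** *There are $\beta_0$ and $M_0$ such that for $\beta\ge\beta_0$ every scale $r\le N/M_0$ is regular. Moreover $\langle\Xi(x,r)^4\rangle\le C$ for all scales.*

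*Proof.* If the first claim fails, there is a sequence with $\beta\to\infty$ and $N/r\to\infty$ in which $r$ is the smallest irregular scale. By (5.7), $P(J(0,r)=0)\to1$. Also $P(\Theta(0,r)\le K/2)\to1$. For $r\to\infty$ this is Proposition 5.5, and for bounded $r$ it holds because $\nabla t\to0$ locally. Then (5.6) shows that $r$ is eventually regular, a contradiction.

The moment bound follows from (5.4) and (5.7) when $r\le N/M_0$. For the boundedly many larger scales on which $\Xi\ne0$, it follows by covering. $\square$

## 6. The running coupling

Let $\bar T=\langle T\rangle$ and $\bar H=-\beta\Delta+k\bar T$. These are convolution operators. Define
$$\kappa(r)=\beta+\frac k2\sum_{e}\ \sum_{|e'-e|\le r}\langle Y(e,e')^2\rangle\,|e-e'|^2 ,$$
where $e$ runs over one horizontal and one vertical edge. For a momentum $p\neq0$ write $\kappa_p=\kappa(1/|p|)$, and let $\omega(p)\asymp|p|^2$ be the symbol of $-\Delta$. By translation invariance there is a function $\eta\ge0$ such that
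$$\big\langle\|(T-\bar T)g\|_{-1}^2\big\rangle=N^{-2}\sum_{p\ne0}\omega(p)\eta(p)|\hat g(p)|^2 .\tag{6.1}$$

**Theorem 6.1.** *If $\beta_0$ is large enough, the following hold uniformly in $\beta\ge\beta_0$ and $N$.*

(i) *For $1\le r\le N$ we have $0\le\kappa(16r)-\kappa(r)\le C$ and $\kappa(r)\ge c\,\beta(r)$. Moreover $\kappa(r)/\beta(r)\to1$ as $r\to\infty$.*

(ii) *The symbol of $\bar H$ is $\omega(p)(\kappa_p+O(1))$.*

(iii) *We have $\eta(p)\le C\log(2+1/|p|)$, and $\eta(p)=o(\log(1/|p|))$ as $p\to0$.*

*Proof.* We prove the bounds first and the two limits afterwards. Theorem 5.6 and translation invariance give
$$\sum_{|e'-e|\ge r}\langle Y(e,e')^2\rangle\le Cr^{-2}.\tag{6.2}$$
This bounds the increments of $\kappa$ from above.

Along any sequence to which Proposition 5.5 applies, average $e$ over a square of side $r$. The moment bound on $\Xi$ allows us to take expectations in (5.8), so
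$$\kappa(16r)-\kappa(r)\longrightarrow\frac k2\int_{1<|z|\le16}\frac{dz}{2\pi^2|z|^2}=\frac k{2\pi}\log16 .\tag{6.3}$$
This applies in particular when $\beta$, $r$ and $N/r$ all tend to infinity. The increments are thus bounded below once all three are large. Increasing $\beta_0$, we obtain $\kappa(r)\ge c\beta(r)$.

For (ii) take $g=e^{ip\cdot x}$. By (6.2), pairs with $|e-e'|>1/|p|$ contribute $O(|p|^2)$ to the symbol. For the other pairs,
$$|[g]|^2=(p\cdot(e-e'))^2+O(|p|^3|e-e'|^3),$$
and the error again contributes $O(|p|^2)$. Invariance under quarter turns replaces the main term by $\frac12|p|^2|e-e'|^2$. This proves (ii).

For (iii), call $(e,e')$ a *$j$-pair* if $r_j\le2|e-e'|<r_{j+1}$, and let $T_j$ be the corresponding part of $T$. Let $\varphi_i(x)=(1-|x|_\infty/r_i)_+$ for $r_i\le N/2$. Since $|\hat\varphi_i(q)|\ge cr_i^2$ for $|q|\le c/r_i$, and $\hat\varphi_0=1$,
$$\|\sigma\|_{-1}^2\le C\sum_ir_i^{-2}\sum_z|(\sigma,\varphi_i(\cdot-z))|^2 .$$
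With $g=e^{ip\cdot x}$ this yields
$$\omega(p)\eta(p)\le C\sum_i\Big(\sum_jb_{ij}\Big)^2,\qquad b_{ij}^2=r_i^{-2}\operatorname{Var}T_j(g,\varphi_i).\tag{6.4}$$
Put $\gamma_j=\min(|p|,1/r_j)$, so that $|[g]|\le Cr_j\gamma_j$ on $j$-pairs.

Suppose $j\le i$. By Lemma 3.1 and (4.1), for any deterministic $w$,
$$\operatorname{Var}\sum Y^2w\le4\sum\langle Y^2\rangle|w|^2 .$$
Here $|[\varphi_i]|\le Cr_j/r_i$, and the relevant pairs have $\sum\langle Y^2\rangle\le Cr_i^2/r_j^2$. Hence $b_{ij}\le C\gamma_jr_j/r_i$.

Suppose $j>i$. Then $|T_j(g,\varphi_i)|\le Cr_j\gamma_jm_0$, where $m_y$ is the sum of $Y^2$ over the $j$-pairs with $e\subset B(y,r_i)$. Average $\langle m_y^2\rangle$ over $y\in r_i\mathbb Z^2\cap B(0,r_j)$ and use $\sum m_y^2\le\max m_y\cdot\sum m_y$. This gives $\langle m_0^2\rangle\le C(r_i/r_j)^{2+\alpha}\langle\Xi(0,r_j)^2\rangle$.

In both cases
$$b_{ij}\le C\gamma_j16^{-\alpha|i-j|/2}.\tag{6.5}$$
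So (6.4) is at most $C\sum_j\gamma_j^2$, which is the bound in (iii).

We can now verify (S) without assuming $\beta\to\infty$. Let $\rho$ be the difference of the two averaging kernels, so that $|\hat\rho(p)|\le C\min(r|p|,1/(r|p|))$. Apply Lemma 4.2 with $g=\bar H^{-1}\rho$. By (4.1), $\langle(\cosh\nabla_et-1)^2\rangle\le C\beta^{-2}$. Together with the bounds just proved, this gives
$$\langle(\rho,t)^2\rangle\le CN^{-2}\sum_{p\ne0}\frac{|\hat\rho(p)|^2}{\omega(p)\kappa_p}\longrightarrow0\qquad(r\to\infty).$$
Thus Proposition 5.5 applies whenever $\beta\ge\beta_0$, $r\to\infty$ and $N/r\to\infty$. The limit in (i) follows from (6.3).

Finally fix $i-j$, and let $j\to\infty$ with $r_j|p|\to0$. Pass to a subsequence on which $p/|p|$ converges. By (5.8), $T_j(g,\varphi_i)/(r_j|p|)$ converges in probability to a constant. It is bounded in $L^4$, so $b_{ij}=o(\gamma_j)$. With (6.4) and (6.5) this proves the limit in (iii). $\square$

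## 7. Restoring the pinning

The measures $P_\nu$ all have the same Hessian, but are not translation invariant. We shall compare them with $P$. Let $\mathcal N$ be the set of $\nu$ with $\sum\nu_x=1$ and $\sum|\nu_x|\le1+2\lambda_0$. Let $\pi_R$ be the uniform probability on $B(0,R)\subset\mathbb Z^2$, projected to $\Lambda$. Define
$$V(R)=\sup_{\nu\in\mathcal N}\operatorname{Var}_\nu\big(t_0-(\pi_R,t)\big),$$
$$\mathsf d_R(t,t')^2=\sum_{e\subset B(0,R)}\Big(\beta\,(\nabla_et-\nabla_et')^2+\sum_{e'}(Y-Y')(e,e')^2\Big),$$
where $Y'=Y(t')$. By Lemma 3.1 and (4.1), a function that is $1$-Lipschitz for $\mathsf d_N$ has variance at most $1$ under every $P_\nu$.

**Lemma 7.1.** *If $\Phi$ is $1$-Lipschitz for $\mathsf d_R$, $1\le R\le N$, and $\nu\in\mathcal N$, then*
$$|\langle\Phi\rangle_\nu-\langle\Phi\rangle|\le C\big(1+\sqrt{V(R)}\big).$$

*Proof.* Along the segment from $\nu$ to $\nu'$, the derivative of the expectation of $\Phi$ is $-k$ times its covariance with $(\nu'-\nu,t)$. By the Schwarz inequality, replacing $\nu$ by $\nu*\pi_R$ changes the expectation by at most $C\sqrt{V(R)}$.

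Next let $R\le R'\le N$. We compare $\nu*\pi_{R'}$ with $\nu*\pi_{2R'}$. Their difference has $\|\cdot\|_{-1}\le C$, and translation by $z$ moves either of them by at most $C|z|/R'$ in this norm.

Let $\bar\Phi$ be the average of the translates of $\Phi$ over $B(0,b)$, where $b=\sqrt{RR'}$. Under either measure, the means of $\Phi$ and $\bar\Phi$ differ by at most $Cb/R'$. Since $\mathsf d_R^2$ is a sum over edges, $\bar\Phi$ is $CR/b$-Lipschitz for $\mathsf d_N$. Its two means therefore differ by at most $CR/b$. The total change is $C\sqrt{R/R'}$, which is summable over $R'=2^jR$.

Once $R'\ge N$, the passage to uniform $\nu$ costs another constant. $\square$

We draw two consequences. First, suppose $P(\mathcal A)\ge\frac12$ and put $D=1+\mathsf d_R(t,\mathcal A)$. Then $\langle D\rangle\le C$. The lemma and (4.1), applied to $D$ and $D^2$, give
$$\langle D^4\rangle_\nu\le C(1+V(R))^2 .\tag{7.1}$$

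Second, $\sqrt\beta\,\nabla_et$ has bounded mean under $P_\nu$, so (4.1) gives $\langle(\cosh\nabla_et-1)^2\rangle_\nu\le C\beta^{-2}$. Therefore
$$\langle\|Hg-\rho\|_*^2\rangle_\nu\le C\Big(\|\nabla g\|^2+\|\bar Hg-\rho\|_{-1}^2+\langle\|(T-\bar T)g\|_*^2\rangle_\nu\Big).\tag{7.2}$$

### 7.1. The trial function

Let $l$ be large, with $r_{l+1}\le N/M_0$. Put $m=\lceil(\log l)^6\rceil$ and $l_0=m^3$. Choose a smooth function $L$ with $L(s)=\log s$ for $s\ge1$ and $L$ constant for $s\le\frac12$. Define
$$\zeta_j(x)=\frac1{2\pi}\Big(L(|x|/r_{j+1})-L(|x|/r_j)+\log16\Big),$$
$$\rho=-\Delta\sum_{l_0\le j<l}\zeta_j,\qquad g=\sum_{l_0\le j<l}\frac{\zeta_j}{\kappa(r_j)}.$$
Each $\zeta_j$ is constant for $|x|\le r_j/2$ and vanishes for $|x|\ge r_{j+1}$.

The sum defining $\rho$ telescopes, and the lattice Laplacian of $\log|x|$ is $O(|x|^{-4})$. Consequently
$$\|\rho-\pi_{r_{l_0}}+\pi_{r_l}\|_{-1}\le C.\tag{7.3}$$
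Also $(\rho,\zeta_j)$ is bounded, and equals $\frac1{2\pi}\log16+o(1)$ for $l_0<j<l-2$. By Theorem 6.1,
$$|(\rho,g)|\le C\log l,\qquad\text{and for fixed }\beta,\quad(\rho,g)=(1/k+o(1))\log l.\tag{7.4}$$

**Lemma 7.2.** *As $l\to\infty$, uniformly in $\nu\in\mathcal N$, $\beta\ge\beta_0$ and $N$,*
$$\langle\|Hg-\rho\|_*^2\rangle_\nu\le o(\log l)+C\,(1+V(r_{l+1}))^2(\log l)^{-4}.$$

*Proof.* We have $|\hat\zeta_j(p)|\le Cr_j^2(1+r_j|p|)^{-6}$ and $|\kappa_p-\kappa(r_j)|\le C(1+|\log(r_j|p|)|)$. Hence the Fourier transforms of $\Delta g$ and of $\bar Hg-\rho$ are both bounded by $C\min(1,r_l|p|)/\kappa_p$.

It follows that the first two terms in (7.2) are at most $C\sum_jj^{-2}\le C$. By (6.1) and Theorem 6.1(iii), it also follows that
$$\langle\|(T-\bar T)g\|_{-1}^2\rangle\le C+\sum_{1\le j\le l}o(j)/j^2=o(\log l).$$
It remains to transfer this estimate to $P_\nu$.

Consider only pairs with $[g]\ne0$, and by symmetry let $|e|\le|e'|$. Let $\ell$ and $\ell'$ be the integer parts of $\log_{16}(1+|e|)$ and $\log_{16}(1+|e'|)$. Let $\bar\ell$ and $\bar\ell'$ be their truncations to $[l_0,l]$. Then $\ell\le l$, and
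$$|[g]|\le C\min\Big\{\log l,\ \frac{1+\bar\ell'-\bar\ell}{\bar\ell}\Big\},\qquad|[\varphi]|\le C\sqrt{1+\ell'}\,\|\nabla\varphi\|.\tag{7.5}$$
Call the pair *near* if $\ell'\le\ell+m$, and *far* otherwise. By (6.2),
$$\sum_{\rm far}\langle Y^2\rangle\sqrt{1+\ell'}\le Cl^2\,16^{-2m}.$$
Using also Lemma 5.4, we find a set $\mathcal A$ with $P(\mathcal A)\ge\frac12$ on which:

(a) $\|(T-\bar T)g\|_{-1}^2=o(\log l)$;

(b) $\sum_{\rm far}Y^2\sqrt{1+\ell'}\le1/l$;

(c) among any $m$ consecutive scales up to $r_l$, at least half are $\delta$-good at $0$.

Let $R=r_{l+1}$ and define $D$ as in (7.1). Given $t$, choose $t'\in\mathcal A$ with $\mathsf d_R(t,t')\le D$. We estimate $\sum(Y^2-Y'^2)[g][\varphi]$ for $H(\varphi,\varphi)\le1$.

For near pairs write $Y^2-Y'^2=2Y(Y-Y')-(Y-Y')^2$. Since $\sum Y^2[\varphi]^2\le1$, the bounds (7.5) show that they contribute at most
$$CDm/l_0+CD^2m/\sqrt{l_0}\le CD^2/\sqrt m .$$

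For far pairs, the terms with $Y'$ contribute at most $C(\log l)/l$, by (b). The terms with $Y$ contribute at most $(\sum_{\rm far}Y^2[g]^2)^{1/2}$. By (b) again, $\sum_{\rm far}Y^2\le CD^2$. So the far pairs with $\bar\ell'-\bar\ell\le m$ give at most $CD^2m^2/l_0^2$ to $\sum_{\rm far}Y^2[g]^2$.

Each remaining pair is separated by $m$ consecutive scales. If $D^2\le\delta^2m/4$, then by (c) at least $m/4$ of these scales are good for $t$. In that case (5.1) bounds the sum of $Y^2$ over the remaining pairs by $Cl\theta^{m/4}\le C/l$. If $D^2>\delta^2m/4$, this sum is at most $CD^2\le CD^4/m$. In both cases
$$\sum_{\rm far}Y^2[g]^2\le CD^4(\log l)^2/m.$$

With (a) we conclude that $\|(T-\bar T)g\|_*^2\le o(\log l)+CD^4(\log l)^{-4}$. Now use (7.1). $\square$

**Lemma 7.3.** *If $\beta_0$ is large enough, then $V(R)\le C\log\log R$ for $16\le R\le N$.*

*Proof.* Put $v(l)=V(r_l)^{1/2}$. By (4.1), $v(l)^2\le C(l+1)/\beta$, and $\sqrt{V(R)}$ changes by at most $C$ when $R$ changes by a bounded factor. Lemmas 4.2 and 7.2, with (7.3) and (7.4), give for large $l$
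$$v(l)\le v(l_0)+C_1\sqrt{\log l}+C\big(1+v(l-1)^2\big)(\log l)^{-2}.$$
Here $\log l_0=o(\log l)$. So there is $l_*$, independent of $\beta$, beyond which the bound $v(l)\le2C_1\sqrt{\log l}$ propagates by induction. For $2\le l\le l_*$ it holds if $\beta_0$ is large. $\square$

The right-hand side in Lemma 7.2 is therefore $o(\log l)$.

### 7.2. Proof of Theorem 1.1

For $-k\le\lambda\le\lambda_0$ set $G(\lambda)=\log\langle e^{\lambda(t_x-t_0)}\rangle_0$. Then
$$G''(\lambda)=\operatorname{Var}_\nu(t_x-t_0),\qquad\nu=(1+\lambda/k)\delta_0-(\lambda/k)\delta_x\in\mathcal N .$$
Let $l$ be the largest integer with $r_{l+1}\le|x|/M_0$, so that $\log l=\log\log|x|+O(1)$. Let $\rho^x$ and $g^x$ be the translates of $\rho$ and $g$ to $x$. By (7.3) and Lemma 7.3, the variable $t_x-t_0-(\rho^x-\rho,t)$ has variance $O(\log l_0)=o(\log l)$.

Apply Lemma 4.2 to $\rho^x-\rho$ and $g^x-g$. The supports near $0$ and near $x$ are disjoint, so (7.4) gives
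$$G''(\lambda)=(2/k+o(1))\log\log|x|,$$
uniformly in $\lambda$. The same lemma shows that $t_x-t_0$ is asymptotically Gaussian.

We have $G(0)=0$. Also $G(-k)=0$, since $\lambda=-k$ just moves the pinning from $0$ to $x$. Hence
$$G(\lambda)=\Big(\frac{\lambda(\lambda+k)}k+o(1)\Big)\log\log|x|,\qquad G'(0)=(1+o(1))\log\log|x| .$$

It remains to pass from $t_x$ to $d=d(u_0,u_x)$. In polar coordinates about $u_0$,
$$e^{t_x}=\cosh d+\sinh d\,\cos\vartheta .$$
By rotation invariance, the direction of $u_x$ is uniform on $S^{n-1}$ and independent of $d$. Thus $\langle e^{\lambda t_x}\rangle_0$ lies between $\frac12$ and $2^\lambda$ times $\langle\cosh^\lambda d\rangle_0$ for $\lambda\ge0$. Furthermore
$$0\le d-t_x\le\log\frac2{1+\cos\vartheta},$$
and the right-hand side has finite mean because $n\ge2$. All assertions follow. $\square$

### 7.3. Proof of Theorem 1.2

Solve $-\Delta h=f$ on the unit torus. Put $\kappa=\kappa(N)$ and, on the lattice, $g=h(\cdot/N)/\kappa$ and $\rho=-\kappa\Delta g$. Then $\rho=N^{-2}f(\cdot/N)+O(N^{-4})$, and the error is negligible by (4.1). Also $\kappa/\beta(N)\to1$ and $\kappa(\rho,g)\to(f,(-\Delta)^{-1}f)$. By Lemma 4.2 it suffices to show that (7.2) is $o(1/\kappa)$ for $\nu=\delta_0$.

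By Theorem 6.1, the first two terms in (7.2) are $O(\kappa^{-2})$, and $\langle\|(T-\bar T)g\|^2_{-1}\rangle=o(1/\kappa)$.

Apply Lemma 5.3 to the marginals of $Y^2$ on $j$-pairs. This gives
$$T_j(\varphi,\varphi)\le C\max_x\Xi(x,r_j)\,\|\nabla\varphi\|^2,$$
where $x$ runs over a grid of mesh $r_j$. By Theorem 5.6 the maximum has mean at most $C(N/r_j)^{1/2}$. On $j$-pairs, $|[g]|\le Cr_j/(N\kappa)$. Summing over $j$, we find a set $\mathcal A$ with $P(\mathcal A)\ge\frac12$ on which
$$\|(T-\bar T)g\|_{-1}^2=o(1/\kappa),\qquad\sum Y^2[g]^2[\varphi]^2\le C\kappa^{-2}\|\nabla\varphi\|^2\quad\text{for all }\varphi .$$

Choose $t'\in\mathcal A$ as before, now with $R=N$, and write $Y^2-Y'^2=(Y-Y')(Y+Y')$. The Schwarz inequality gives
$$\|(T-\bar T)g\|_*^2\le o(1/\kappa)+CD^2\kappa^{-2}.$$
By (7.1) and Lemma 7.3, $\langle D^2\rangle_0\le C\log\log N=o(\kappa)$. This completes the proof. $\square$

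## 8. Appendix: Homogenization by compactness

We prove Proposition 5.5, using only the results that precede it. We may pass to subsequences freely. Fix the additive constant in $t$ by requiring zero average on $B(0,r)$.

**Minimal energies are asymptotically deterministic.** Consider the countable family of constraints $\mathcal C$ on $\mathbb R^2$ with mesh $16^{-i}$ and rational intervals. Let $m(\mathcal C)$ be the minimal energy for the constraint dilated by $r$. We claim that, unless $m(\mathcal C)$ is identically $0$ or $\infty$, its ratio to its median tends to $1$ in probability.

Otherwise there are two events, with probabilities bounded below, on which the values of $\log m(\mathcal C)$ are separated by a fixed positive amount. By (5.7) and (S), we may shrink both events so that $J$ is bounded on the relevant region and the averages of $t$ on each fixed dilated square tend to zero. By (4.2) we can pick $t$ in the lower event and $t+g$ in the upper one with $\|\nabla g\|$ bounded. Then (5.3) and Lemma 5.3 give $\int e^{2g}d\mu\to1$. This contradicts (5.5).

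Let $a$ be the median of $\mathsf C(0,r)$. By Skorokhod's representation we may assume that, almost surely, each $J(rz,r)$ with $z\in\mathbb Z^2$ stays bounded, and each $m(\mathcal C)/a$ converges to a constant $m_\infty(\mathcal C)\in[0,\infty]$. By (S) and the symmetries of $P$, these constants are invariant under quarter turns and under translations by $16^{-i}\mathbb Z^2$. The same holds for the dual network, with a normalization $a^*$. The rest of the argument is deterministic.

**The limiting form.** Put $\mathcal E_r=\mathcal E/a$. For $f\in C_c(\mathbb R^2)$ write $u_r\to f$ if $\max_x|u_r(x)-f(x/r)|\to0$. Composing $u_r$ with a $(1+o(1))$-Lipschitz map, we can arrange that $u_r=f(\cdot/r)$ on finitely many prescribed level sets of $f$, including $\{f=0\}$.

Choose constraints $\mathcal C_i$ of mesh $16^{-i}$ as follows. If $Q$ meets $\operatorname{supp}f$, let $I_Q$ lie between the $1/i$- and $2/i$-neighborhoods of $f(Q)$. Otherwise let $I_Q=\{0\}$. Every sequence $u_r\to f$, adjusted as above, eventually satisfies $\mathcal C_i$. Conversely, the minimizers for $\mathcal C_i$ are uniformly close to $f$ when $i$ is large.

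It follows that $\mathcal E_\infty(f)=\lim_im_\infty(\mathcal C_i)$ exists and is the $\Gamma$-limit of $\mathcal E_r$. That is, $\liminf\mathcal E_r(u_r)\ge\mathcal E_\infty(f)$ whenever $u_r\to f$, and some *recovery sequence* has $\mathcal E_r(u_r)\to\mathcal E_\infty(f)$.

The following properties pass to the limit:

- $\mathcal E_\infty$ is a quadratic form, lower semicontinuous for uniform convergence.
- It is invariant under quarter turns and, by semicontinuity, under all translations.
- $\mathcal E_\infty(f,f')=0$ if both have finite energy and $f'$ is constant near $\operatorname{supp}f$.
- $\mathcal E_\infty(F(f_1,\dots,f_q))\le\operatorname{Lip}(F)^2\sum_i\mathcal E_\infty(f_i)$ if $F(0)=0$.

By convexity, mollification does not increase $\mathcal E_\infty$.

The potentials of $\mathsf C(0,r)$ are equicontinuous, so some nonzero function has finite energy. After mollification it is smooth. Given a ball, finitely many of its translates and quarter turns form a map $\Psi$ with $|\Psi(z)-\Psi(z')|\ge c\min(1,|z-z'|)$ for $z$ in the ball and all $z'$. Every Lipschitz $f$ supported in the ball is then a Lipschitz function of $\Psi$. Hence $\mathcal E_\infty(f)\le C\operatorname{Lip}(f)^2$.

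By the Schwartz kernel theorem, locality and translation invariance, $\mathcal E_\infty$ is given on $C_c^\infty$ by a differential operator with constant coefficients. The Lipschitz bound limits its order to two. The remaining properties force $\mathcal E_\infty(f)=\sigma\int|\nabla f|^2$ with $0\le\sigma<\infty$.

Let $c_0$ be the continuum capacity of the square annulus. A recovery sequence for its potential gives $1\le\sigma c_0$, so $\sigma>0$. By mollification and semicontinuity, the formula for $\mathcal E_\infty$ extends to $C_c$. Rescale $a$ and $a^*$ so that $\sigma=1$ for both networks. Equicontinuity of potentials then gives
$$\mathsf C(rz,\epsilon r)/a\to c_0,\qquad\mathsf C^*(rz,\epsilon r)/a^*\to c_0\tag{8.1}$$
for all dyadic $z$ and $\epsilon$, and the potentials converge uniformly.

**Harmonic functions.** Let $\varphi_r$ be a recovery sequence for $\varphi\in C_c^\infty$. Suppose $F_r\to F$ uniformly, with bounded energy, near $\operatorname{supp}\varphi$. Then
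$$\mathcal E_r(F_r,\varphi_r)\longrightarrow-\int F\Delta\varphi .\tag{8.2}$$
To see this, multiply $F_r$ by a recovery sequence for a cutoff, apply the lower bound to $\varphi_r\pm\epsilon F_r$, and let $\epsilon\to0$. If $0\le\varphi\le1$, the hypotheses are needed only near the closure of $\{0<\varphi<1\}$.

Bounded harmonic functions $h_r$ are locally equicontinuous, and have locally bounded energy by (5.2). By (8.2), any limit $h$ is harmonic. Moreover
$$\frac1a\sum_e(\varphi_r)_e\,c_e(\nabla_eh_r)^2=-\tfrac12\mathcal E_r(h_r^2,\varphi_r)\longrightarrow\int\varphi|\nabla h|^2 .\tag{8.3}$$

**Duality.** We show that $\limsup aa^*\le1$. Suppose instead that $aa^*\to b\in(1,\infty]$. Let $u_r\to u$ be the potentials of $\mathsf C(0,r)$.

In the annulus define a conjugate function $u_r^*$ on dual sites by rotating the current $c\nabla u_r/a$. It is locally defined, harmonic for the dual network, and has period $\mathsf C(0,r)/a\to c_0$. By Lemma 5.1 and (8.1), its oscillation is locally bounded. A subsequence therefore converges to a multivalued harmonic function $u^*$.

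Applying (8.3) to both networks gives $|\nabla u^*|^2=|\nabla u|^2/b$. Integrating along a level curve of $u$, we obtain
$$c_0\le\oint|\nabla u^*|=c_0/\sqrt b,$$
a contradiction. By (8.1), $\limsup\Theta(0,r)\le c_0^2\le K/4$. This is the first assertion.

**The Green's function.** Let $v_r$ be the potential of a unit current from $ry$ to $ry_0$ in the network $c/a$. Take two sites $x,x'$ with $v_r(x)>v_r(x')$ in a ball $B(rz,\epsilon r)$ well away from the poles. The truncation of $v_r$ to $[v_r(x'),v_r(x)]$ has energy at most $v_r(x)-v_r(x')$. By the maximum principle it takes both extreme values on every circuit around the ball that does not enclose a pole. Lemma 5.1 gives
$$v_r(x)-v_r(x')\le a\,\mathsf C^*(rz,\epsilon r)\le C.$$

Thus, after subtracting a constant, $v_r$ has subsequential limits that are harmonic off the poles. By the maximum principle, a limit is bounded at infinity, bounded below near $y$ and bounded above near $y_0$. By (8.2) its fluxes at the poles are $\pm1$. Bôcher's theorem and Liouville's theorem identify it as
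$$\frac1{2\pi}\log\frac{|z-y_0|}{|z-y|}+\text{const}.$$
The argument allows $y$ to vary with $r$, so the convergence is locally uniform in $(z,y)$.

Let $\varphi,\psi\ge0$ be smooth with disjoint compact supports. Choose distinct points $z_0,y_0$ outside them. Put $G_r(z,y)=v_r(rz)-v_r(rz_0)$ and call its limit $G$. By reciprocity, $G_r$ is harmonic in each variable near the supports. Furthermore
$$Y(e,e')=a^{-1}\sqrt{c_ec_{e'}}\;\nabla_e\nabla_{e'}G_r .$$
Take non-negative recovery sequences $\varphi_r,\psi_r$. By (8.3), uniformly near $\operatorname{supp}\psi$,
$$F_r(y):=\frac1a\sum_e(\varphi_r)_e\,c_e\big(\nabla_eG_r(\cdot,y)\big)^2\longrightarrow F(y)=\int\varphi\,|\nabla_zG|^2dz .$$

By the Schwarz inequality, the local energy of $F_r$ is at most $C\sup F_r$ times a sum of $Y^2$ over pairs at macroscopic distance. That sum is bounded, by (5.1) and the bound on $J$. So (8.2) applies once more:
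$$\sum_{e,e'}(\varphi_r)_e(\psi_r)_{e'}Y(e,e')^2=-\tfrac12\mathcal E_r(F_r,\psi_r)\longrightarrow\iint\varphi(z)\psi(y)\,|\nabla_z\nabla_yG|^2dz\,dy .$$
Since $|\nabla_z\nabla_yG|^2=1/(2\pi^2|z-y|^4)$, this proves (5.8). $\square$
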